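\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ep}{\varepsilon}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[Regularization for arbitrary vortex motions]{Regularization for arbitrary vortex motions on $\mathbb S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all limits, in the sense of measures, of smooth solutions to the incompressible Euler equation on $\mathbb S^2$ with vorticity bounded in $L^1$. The nonlinearity leaves no trace: a path of measures is such a limit if and only if it is bounded and satisfies a linear Lipschitz condition. In particular, every smooth path with constant angular momentum is a limit, and point vortices in the limit need not obey the Kirchhoff--Routh law. It follows that smooth solutions are dense in $C_tL^p_x$, $p<2$, among all incompressible flows with constant angular momentum. The construction adds one thin dipole, which is shot from vortex to vortex and carries momentum between them. On long time intervals an arbitrarily weak dipole suffices to connect, approximately, any two states with the same angular momentum. The kinetic energy of the approximating solutions is not bounded.
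\end{abstract}

\maketitle

{\small{\bf Keywords:} Euler equation on $\mathbb S^2$; Point vortices; Weak limits of smooth solutions; Dipole scattering; Topological transitivity

{\bf 2020 MSC} Primary: 76B47; Secondary: 35Q31, 76B03.}

\section{Introduction}

An ideal incompressible fluid on the unit sphere $\Sp\subset\mathbb R^3$ obeys the Euler equation
\begin{equation}\label{euler}
\partial_t\omega+\boldsymbol v\cdot\nabla\omega=0,\qquad
\boldsymbol v(t,x)=\int_{\Sp}\frac{y\times x}{|x-y|^2}\,\omega(t,y)\,dy,\qquad \int_{\Sp}\omega\,dx=0.
\end{equation}
Here $\omega$ is the vorticity, $dx$ is the area element, and the unit of time absorbs the factor $1/2\pi$ of the Biot--Savart law. Smooth data give global smooth solutions (see \cite{Tay}). They conserve the total vorticity $\|\omega\|_{L^1}$ and the angular momentum $J(\omega)=\int x\,\omega\,dx$.

Fix nonzero circulations $\kappa_1,\dots,\kappa_N$ with sum zero, and let $\mathcal Z\subset(\Sp)^N$ be the set of configurations of $N$ distinct points. For $z\in\mathcal Z$ we write $\omega_z=\sum_i\kappa_i\boldsymbol\delta_{z_i}$ and $J(z)=\sum_i\kappa_iz_i$. The point vortex system is
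\begin{equation}\label{pv}
\dot z_i=U_i(z):=\sum_{j\ne i}\kappa_j\frac{z_j\times z_i}{|z_i-z_j|^2}.
\end{equation}
It conserves $J$ and the Kirchhoff--Routh function $\mathcal K(z)=-\sum_{i<j}\kappa_i\kappa_j\ln|z_i-z_j|$.

Let $\mathcal M$ be the space of finite signed measures on $\Sp$ with total mass zero, normed by the total variation. We say that a path $\omega:[0,T]\to\mathcal M$ \emph{can be regularized} if there is a sequence of smooth solutions $\omega_\ep$ to \eqref{euler} such that
\begin{equation}\label{reg}
\sup_\ep\|\omega_\ep\|_{L^1}<\infty,\qquad
\sup_{0\le t\le T}|\langle\omega_\ep(t)-\omega(t),\zeta\rangle|\to0\quad\text{for all }\zeta\in C(\Sp).
\end{equation}

In the plane, Marchioro and Pulvirenti \cite{MP} regularized every collision-free solution of the point vortex system, and D\'avila, del Pino, Musso and Wei \cite{DDMW} did so with precise asymptotics in the cores. Time-periodic regularizations by patches were obtained in \cite{HHM,HHR}, and Cao and Wang \cite{CW} proved that nearly radial concentrated vortices in a bounded domain can persist for all time. On the sphere, Sakajo and Zou studied traveling waves that concentrate at critical points of the Kirchhoff--Routh function in a rotating frame, first with patches \cite{SZ0} and then with $C^1$ vorticity \cite{SZ}; see also \cite{CLW}. In all these works the limit obeys the point vortex law.

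The complementary problem is to describe all limits of classical solutions. It goes back to DiPerna and Majda \cite{DM}. Delort \cite{De} proved that the limit is a weak solution when the energy is locally bounded and the singular part of the vorticity has one sign, and Schochet \cite{Sch} obtained the analogous result for limits of point vortex systems. In general the limit equation contains a defect measure, see Poupaud \cite{Pou}. Convex integration shows that \emph{weak} solutions are very flexible \cite{DS,BCK}, but it does not produce classical solutions. We know of no earlier description of the set of limits \eqref{reg}.

In this paper we determine that set. To begin with, let us change the interaction between the vortices by arbitrary coefficients $f_{ij}(t)=f_{ji}(t)$:
\begin{equation}\label{ctrl}
\kappa_i\dot z_i=\kappa_iU_i(z)+\sum_{j\ne i}f_{ij}(t)\,z_j\times z_i .
\end{equation}
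We abbreviate this as $\dot z=U+\sum_{i<j}f_{ij}X_{ij}$. Let $L_{ij}$ be the geodesic distance from $z_i$ to $z_j$, let $f^\pm\geq0$ be the positive and negative parts of $f$, and define the \emph{cost}
\begin{equation}\label{cost}
\mathcal C(z,f)=\sum_{i<j}\big[f_{ij}^+L_{ij}+f_{ij}^-(2\pi-L_{ij})\big]\sin L_{ij}.
\end{equation}

\begin{theorem}\label{thm1}
Suppose that $z:[0,T]\to\mathcal Z$ solves \eqref{ctrl} with piecewise continuous $f_{ij}$, and that $\Gamma>0$ satisfies $\sup_t\mathcal C(z(t),f(t))<\Gamma^2$. Then there are smooth solutions $\omega_\ep$ to \eqref{euler} with the following properties:
\begin{itemize}
\item[(i)] $\omega_\ep(t)\rightharpoonup\omega_{z(t)}$ in the sense of \eqref{reg}.
\item[(ii)] $\omega_\ep(0)$ is a sum of $N+2$ functions of constant sign, with disjoint shrinking supports and circulations $\kappa_1,\dots,\kappa_N,\Gamma,-\Gamma$. In particular $\|\omega_\ep\|_{L^1}=\sum_i|\kappa_i|+2\Gamma$.
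\end{itemize}
The hypothesis holds, for some $f$ and $\Gamma$, for every $C^1$ path in $\mathcal Z$ along which $J$ is constant and the $N$ points never all lie on one great circle.
\end{theorem}

For example, any configuration that is not contained in a great circle can be held at rest in the limit, or rotated about $J$ at any speed. The excess $2\Gamma$ cannot be removed. If $\|\omega_\ep\|_{L^1}\to\sum_i|\kappa_i|$, then the limit solves \eqref{pv}, by Lemma \ref{lem-smooth}.

For general vorticity we need the size of the trace-free Hessian of $\zeta\in C^\infty(\Sp)$,
$$[\zeta]=\max\big\{\nabla^2\zeta(x)(e,e')\ \big|\ x\in\Sp,\ e,e'\in T_x\Sp\text{ orthonormal}\big\}.$$
It vanishes exactly on the affine functions of $x$. Our main result is the following.

\begin{theorem}\label{thm2}
A path $\omega:[0,T]\to\mathcal M$ can be regularized if and only if there are constants $A,B$ such that:
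\begin{itemize}
\item[(i)] $\|\omega(t)\|_{\mathcal M}\le A$ for all $t$.
\item[(ii)] $|\langle\omega(t)-\omega(s),\zeta\rangle|\le B|t-s|\,[\zeta]$ for all $s,t$ and all $\zeta\in C^\infty(\Sp)$.
\end{itemize}
In that case one can achieve $\limsup\|\omega_\ep\|_{L^1}\le A+2\sqrt{B+A^2/2}$. Both conditions hold for every smooth path in $\mathcal M$ with constant angular momentum.
\end{theorem}

The proof shows that the limits of exact point vortex systems with bounded $\sum_i|\kappa_i|$ form the same set. In terms of the velocity we obtain a density statement.

\begin{corollary}\label{cor}
Let $1\le p<2$. Every divergence-free field $\boldsymbol v\in C([0,T];L^p(\Sp))$ with $\int x\times\boldsymbol v\,dx$ independent of $t$ is a limit in $C([0,T];L^p(\Sp))$ of smooth solutions to the Euler equation.
\end{corollary}

This fails for $p\ge2$, where every such limit is a weak solution.

A weak dipole has a small effect on a bounded time interval. On long intervals, angular momentum is again the only obstruction.

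\begin{theorem}\label{thm3}
The following statements hold.
\begin{itemize}
\item[(i)] Let $N\ge3$, let $z^0,z^1\in\mathcal Z$ satisfy $J(z^0)=J(z^1)$, and let $\Gamma>0$ be arbitrary. Then there are smooth solutions $\omega_\ep$ as in Theorem \ref{thm1}\,(ii) and times $T_\ep\geq0$ such that $\omega_\ep(0)\rightharpoonup\omega_{z^0}$ and $\omega_\ep(T_\ep)\rightharpoonup\omega_{z^1}$.
\item[(ii)] Let $\mu_0,\mu_1\in\mathcal M$ satisfy $J(\mu_0)=J(\mu_1)$. Then there are smooth solutions $\omega_\ep$ and times $T_\ep\geq0$ such that
$$\omega_\ep(0)\rightharpoonup\mu_0,\qquad\omega_\ep(T_\ep)\rightharpoonup\mu_1,\qquad\|\omega_\ep\|_{L^1}\to\max\{\|\mu_0\|_{\mathcal M},\|\mu_1\|_{\mathcal M}\}.$$
\end{itemize}
\end{theorem}

Point vortex systems have stable relative equilibria \cite{LMR} and invariant tori \cite{Kh}. By (i), neither confines the vortices once an arbitrarily weak dipole is admitted. Part (ii) is a counterpart, in the weak topology and with no external force, of the instability in the energy norm studied by Shnirelman \cite{Shn}. As in \cite{SZ}, a change of frame carries all the results over to the rotating sphere.

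We stress one limitation. Our velocities are bounded in weak $L^2$ but not in $L^2$. The question of DiPerna and Majda for sequences of bounded energy is therefore not answered here.

Several ingredients of the proof come from earlier work. Bru\`e, Colombo and Kumar \cite{BCK} use a small fast dipole as the carrier of Reynolds stress in convex integration, and Dorsz and Glass \cite{DG} steer point vortices by one externally driven vortex. Our dipole is not driven: its whole itinerary is encoded in the initial datum. Prescribing an itinerary among point scatterers is the idea behind the collision chains of Bolotin and MacKay \cite{BM}.The use of fast symbolic dynamics to steer slow variables appears in \cite{BG,GT}. The reduction of the three-vortex problem is classical \cite{Ar}, the duality in Section \ref{sec3} is that of Michell trusses \cite{BGS}, and Section \ref{sec4} follows the recurrence principle of Lobry \cite{Lo}.

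In Section \ref{sec2} we prove Theorem \ref{thm1}. We first describe the approximate motion, then solve the scattering problem, and reduce the construction to shooting in one parameter. In Section \ref{sec3} we approximate a general path by solutions of \eqref{ctrl} with bounded cost, which gives Theorem \ref{thm2}. Section \ref{sec4} contains the proof of Theorem \ref{thm3}.

\section{Regularization for the case of point vortices}\label{sec2}

We add to \eqref{pv} two vortices $y_\pm$ with circulations $\pm\Gamma$, and put
$$p=y_+-y_-,\qquad w=|p|,\qquad n=\frac pw,\qquad q=\frac{y_++y_-}{|y_++y_-|},\qquad\tau=n\times q.$$
Under their mutual interaction alone, $\dot y_\pm=(\Gamma/w)\,n\times y_\pm$. So the center $q$ runs along a great circle in the direction $\tau$ with speed $\Gamma/w$, and the pair carries the angular momentum $\Gamma wn$. The product of speed and momentum does not depend on the width $w$. This is why an infinitely thin dipole can exert a finite force.

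\subsection{The approximate solution}

Let $\mathcal Z'\subset\mathcal Z$ consist of the configurations with no antipodal pair. A \emph{leg} $\lambda$ from $i$ to $j$ is a choice of one of the two great circle arcs from $z_i$ to $z_j$, the shorter or the longer. For $z\in\mathcal Z'$ let $\ell_\lambda(z)\in(0,2\pi)\setminus\{\pi\}$ be its length, and set
\begin{equation}\label{V}
n_\lambda=\frac{z_i\times z_j}{\sin\ell_\lambda},\qquad
V_\lambda=\frac{\Gamma^2}{\ell_\lambda\sin\ell_\lambda}X_{ij}.
\end{equation}
Thus $\kappa_j(V_\lambda)_j=-\kappa_i(V_\lambda)_i=\Gamma^2n_\lambda/\ell_\lambda$, and the other components vanish. The reversed leg has the same $\ell_\lambda$ and $V_\lambda$.

We call a leg \emph{free} at $z$ if its arc contains no further vortex. This is an open condition. The vortices on any leg $\lambda$ cut it into free legs $\lambda'$ with the same axis $n_\lambda$, and
\begin{equation}\label{split}
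V_\lambda(z)=\sum_{\lambda'}\frac{\ell_{\lambda'}}{\ell_\lambda}V_{\lambda'}(z).
\end{equation}
In particular, any two vortices are joined by a sequence of at most $N$ free legs.

A \emph{chain} is a continuous path $\bar z:[0,T]\to\mathcal Z'$ of the following kind. The interval $[0,T]$ is divided into finitely many closed intervals, and on each of them $\bar z$ solves $\dot z=U+V_\lambda$ for some leg $\lambda$ that stays free.

\begin{lemma}\label{lem-chain}
Under the hypothesis of Theorem \ref{thm1}, the path $z$ is a uniform limit of chains.
\end{lemma}

\begin{proof}
The antipodal configurations form finitely many submanifolds of codimension two. Hence the initial points whose solutions of \eqref{ctrl} meet them form a null set. After an arbitrarily small change of $z(0)$, we may assume that $z$ stays in $\mathcal Z'$ and still has cost below $\Gamma^2$.

For each pair $i<j$, give the weight $f_{ij}\ell_\lambda\sin\ell_\lambda/\Gamma^2$ to the leg from $i$ to $j$ for which this number is nonnegative. The weights add up to $\mathcal C/\Gamma^2<1$. Distribute the remaining weight over the two legs from $1$ to $2$ in proportion to their lengths. These two contributions cancel by \eqref{V}. We obtain
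$$\dot z=U(z)+\sum_\lambda\theta_\lambda(t)V_\lambda(z),\qquad\theta_\lambda\ge0,\quad\sum_\lambda\theta_\lambda=1.$$

Fix $\eta>0$. Cover a compact neighborhood of the path in $\mathcal Z'$ by finitely many balls of radius at most $\eta$, such that a leg which is free at the center of a ball is free in the whole ball. Let the time step $h$ be much smaller than a Lebesgue number of this cover.

Suppose that the chain has been constructed up to time $t$. Choose a ball, with center $z'$, that contains all points which can be reached from $\bar z(t)$ in time $h$. Let $\bar\theta_\lambda$ be the mean of $\theta_\lambda$ over $[t,t+h]$. By \eqref{split}, $\sum\bar\theta_\lambda V_\lambda(z')$ is a convex combination of the fields of legs that are free at $z'$. We use these legs one after another, for the corresponding fractions of $h$. Then
$$\bar z(t+h)-\bar z(t)=h\Big(U+\sum_\lambda\bar\theta_\lambda V_\lambda\Big)(\bar z(t))+O(h\eta+h^2).$$
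All the fields are Lipschitz on the fixed neighborhood. Starting from $\bar z(0)=z(0)$, Gronwall's inequality gives $|\bar z-z|\le C(\eta+h)$ on $[0,T]$.
\end{proof}

\subsection{The scattering problem}

Near a vortex $z_j$, the dipole is described by three vortices $y_+,y_-,z$ in the plane with circulations $1,-1,k$, where $k=\kappa_j/\Gamma$. A planar vortex of circulation $\kappa$ at the origin induces the velocity $\kappa x^\perp/|x|^2$. In this subsection $q$ is the midpoint of $y_\pm$, $\tau=-n^\perp$, and
$$z-q=X\tau+Yn.$$
The next lemma says that a vortex of any strength can turn the dipole through any angle.

\begin{lemma}\label{lem-scat}
For every $k\ne0$ there is a compact interval $\mathcal I=[b_1,b_2]$ such that the following holds for all large $R$. For $b\in\mathcal I$, the planar solution that starts from $(X,Y,w)=(R,b,1)$ has no collision on $[0,3R]$. At time $3R$ it satisfies $\frac12<w<2$ and $X<-Rw$. The angle $\Theta_R(b)$ through which $n$ has turned satisfies
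$$|\Theta_R(b_1)-\Theta_R(b_2)|>6\pi.$$
\end{lemma}

\begin{proof}
Reflecting the plane and changing the sign of all circulations, we may assume $k>0$. Let $r_\pm=|y_\pm-z|$, so that $r_\pm^2=X^2+(Y\mp w/2)^2$, and let $\vartheta$ be the polar angle of $n$. The two components of the equation for $p$ are
\begin{equation}\label{red}
\dot w=-\frac{2k\,wXY}{r_+^2r_-^2},\qquad
\dot\vartheta=\frac{k\,(X^2+w^2/4-Y^2)}{r_+^2r_-^2}.
\end{equation}
Put $s=r_+/r_-$. The energy and the integral $\sum\kappa_i\kappa_jr_{ij}^2$ show that $ws^{-k}$ and $2kwY+w^2$ are conserved. For $b>0$ consider the states with
$$w=s^k,\qquad 2kwY+w^2=2kb+1,\qquad 0<s<1.$$
There $r_-^2-r_+^2=2wY=G(s):=2b+(1-s^{2k})/k>0$. The triangle has area $w|X|/2$, so Heron's formula gives
$$4w^2X^2=\Big(\frac{1+s}{1-s}G(s)-s^{2k}\Big)\Big(s^{2k}-\frac{1-s}{1+s}G(s)\Big).$$
The first factor is positive, since $s^{-2k}-1\ge2k(1-s)$. The second has positive derivative in $s$, is negative at $s=0$ and is positive at $s=1$. So it has a unique zero $s_b\in(0,1)$, which is simple. Both facts remain true at $b=0$.

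By \eqref{red}, $\dot s$ is $-X$ times a positive function of $s$. Hence for $b>0$ these states form one orbit modulo rigid motions. Along it $s$ decreases from $1$ to $s_b$, turns in finite time because the zero is simple, and returns to $1$. As $t\to\mp\infty$ we have
$$X\to\pm\infty,\qquad w\to1,\qquad Y\to b,\qquad\dot X\to-1,\qquad\dot\vartheta=O(X^{-2}),$$
locally uniformly in $b>0$. The total deflection is the continuous function
$$\Theta(b)=2k\int_{s_b}^1\frac{X^2+w^2/4-Y^2}{|X|\,G(s)}\,s^{k-1}\,ds .$$

We claim that $\Theta(b)\to+\infty$ as $b\to0$. Indeed
$$r_-^2=\frac{G(s)}{1-s^2}\ge\frac{1-s^{2k}}{k(1-s^2)}\to1\qquad\text{as }s\to1.$$
Fix $s^*$ close to $1$. For $s^*\le s<1$ and small $b$, the number $Y$ is small and $X^2=r_-^2-(Y+w/2)^2\ge\frac12$. So the integrand is at least $c/(b+1-s)$ there. The integral over $[s_b,s^*]$ stays bounded, because $s_0$ is a simple zero. This proves the claim.

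Choose $0<b_1<b_2$ with $\Theta(b_1)-\Theta(b_2)>7\pi$. After a dilation by the factor $1+O(R^{-2})$, the state $(R,b,1)$ lies on the incoming branch of the orbit with parameter $b+O(R^{-2})$. Therefore, as $R\to\infty$, we have $w\to1$ and $X/R\to-2$ at time $3R$, and $\Theta_R\to\Theta$ uniformly on $\mathcal I$.
\end{proof}

We write $\mathcal I_j$ for the interval that belongs to $k=\kappa_j/\Gamma$.

\subsection{The reduction}

Fix a chain $\bar z$, and prolong its last piece slightly beyond $T$. Let $\mathcal S$ be the compact set of pairs $(z,\lambda)$ of the following two kinds: $z$ lies on a piece of the chain and $\lambda$ is the leg of that piece or its reverse; or $z$ is an endpoint of a piece and $\lambda$ is free at $z$. Choose $\rho\in(0,\frac1{100})$ so that, for $(z,\lambda)\in\mathcal S$, the leg $\lambda$ is free and $n_\lambda$ varies by less than $\frac1{10}$ in the $2\rho$-neighborhood of $z$.

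We take $R$ large and then $\ep$ small depending on $R$. Constants in $O(\cdot)$ do not depend on $R$ or $\ep$, and those in $O_R(\cdot)$ do not depend on $\ep$. We consider states of the $N+2$ vortices whose conserved energy satisfies
\begin{equation}\label{energy}
\mathcal K(z)+\Gamma^2\ln w-\Gamma\sum_m\kappa_m\ln\frac{|y_+-z_m|}{|y_--z_m|}=\Gamma^2\ln\ep+O(R^{-1}).
\end{equation}
Whenever $r:=\min_m|q-z_m|\ge Rw$, this gives
\begin{equation}\label{width}
w=\ep D(z)\big(1+O(R^{-1})\big),\qquad D=e^{-\mathcal K/\Gamma^2}.
\end{equation}
So errors in the width do not accumulate from one encounter to the next.

Let $\lambda$ be a leg ending at $j$. We say that the dipole \emph{arrives along $\lambda$ with impact parameter $b\in\mathcal I_j$} if \eqref{width} holds and
$$z_j\cdot q>0,\qquad z_j\cdot\tau=Rw,\qquad z_j\cdot n=bw,\qquad|n-n_\lambda(z)|\le\tfrac1{10}.$$
At an arrival we assign the momentum of the dipole to its target. That is, we define $Z\in(\mathbb R^3)^N$ by
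$$Z_j=z_j+\Gamma p/\kappa_j,\qquad Z_m=z_m\quad(m\ne j).$$
Then $\sum_m\kappa_mZ_m$ is the conserved angular momentum of all $N+2$ vortices. Finally we put
$$F_\lambda=\frac{\ell_\lambda D}{\Gamma}\,(U+V_\lambda,\,1).$$

\begin{lemma}\label{lem-step}
Let $\lambda$ be a leg ending at $j$, and $\lambda'$ a leg from $j$ to $l$. Consider a continuous family of states satisfying \eqref{energy}, indexed by a compact interval $P$. Assume that all their configurations lie within $\rho$ of two points $z^*,z^{**}$ with $(z^*,\lambda),(z^{**},\lambda')\in\mathcal S$. Assume also that in each state the dipole arrives along $\lambda$, and that $b(P)=\mathcal I_j$.

Then there are a compact interval $P'\subset P$ and a continuous function $\Delta t>0$ on $P'$ with the following properties. The solutions have no collision for the time $\Delta t$. After this time the dipole arrives along $\lambda'$, the new impact parameter maps $P'$ onto $\mathcal I_l$, and
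\begin{equation}\label{incr}
(\Delta Z,\Delta t)=\ep F_{\lambda'}(z)+O(\ep/R).
\end{equation}
In between, $w$ and the displacement of $z$ are $O_R(\ep)$.
\end{lemma}

\begin{proof}
\emph{Step 1: the encounter.} Rescale lengths near $z_j$ by the initial width $w$, and time by $w^2/\Gamma$. The other vortices induce a bounded velocity, which is $O(\ep)$ in the new units. So for fixed $R$ and $\ep\to0$, the motion of $y_\pm,z_j$ on the rescaled interval $[0,3R]$ converges uniformly to the planar motion of Lemma \ref{lem-scat}. This stage lasts $O_R(\ep^2)$. It moves $y_\pm,z_j$ by $O_R(\ep)$ and the other vortices by $O_R(\ep^2)$. At its end, $w$ is comparable to $\ep$ and $z_j\cdot\tau<-Rw$.

Let $\phi:P\to\mathbb R$ be a continuous determination of the angle about $z_j$ from $n_{\lambda'}(z)$ to $n$ at the end of this stage. The same angle at the start of the stage varies by less than $\pi$ over $P$. Hence $\phi(P)$ has length greater than $4\pi$. Fix a small $\alpha>0$, depending only on $\mathcal S$ and $\rho$. After adding a multiple of $2\pi$ to $\phi$, we find a compact subinterval $P_1$ with $\phi(P_1)=[-\alpha,\alpha]$.

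\emph{Step 2: the flight.} We now work on $P_1$. As long as $r\ge Rw/2$ and $z$ stays within $\rho/2$ of its initial value, the equations of motion give
\begin{equation}\label{flight}
\dot q=\frac\Gamma w\tau+O(r^{-1}),\qquad
|\dot n|+\frac{|\dot w|}w=O(r^{-2}),\qquad
\dot z_m=U_m(z)+O(wr^{-2}).
\end{equation}
Hence $\dot\tau=-(\Gamma/w)q+O(r^{-2})$. If $z_m$ is the vortex nearest to $q$, then differentiating $z_m\cdot\tau=(z_m-q)\cdot\tau$ yields
\begin{equation}\label{long}
\frac d{dt}(z_m\cdot\tau)=-\frac\Gamma w\big(z_m\cdot q+O(R^{-1})\big).
\end{equation}

We argue by continuity, assuming in addition that $n$ and $\ln w$ have changed by at most $\alpha$ since the end of Step 1. By \eqref{flight}, $q$ follows the arc of $\lambda'$ within a distance $O(\alpha+R^{-1})$, at a speed comparable to $1/\ep$. Meanwhile the vortices move by at most $O(R^{-2})$. Since $\lambda'$ is free and $\alpha$ is small, $r$ is bounded below except in two small fixed balls, one about $z_j$ and one about $z_l$.

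In the first ball, \eqref{long} shows that $-z_j\cdot\tau$ increases at a rate at least $c/\ep$, from an initial value larger than $Rw$. In the second ball, $z_l\cdot\tau$ decreases at such a rate. We stop when $z_l\cdot\tau=Rw$. In both balls $r\ge|z_m\cdot\tau|$. So the condition $r\ge Rw/2$ persists, and
\begin{equation}\label{int}
\int r^{-2}\,dt\le C\ep+C\ep\int_{cR\ep}^\infty\frac{ds}{s^2}=O(R^{-1}).
\end{equation}
Thus $n$ and $\ln w$ change only by $O(R^{-1})$, which closes the argument. Since $R\dot w=O(1/(R\ep))$, the stopping surface is crossed transversally. The stopping time is therefore continuous on $P_1$.

\emph{Step 3: the aim.} At the stopping time,
$$z_l\cdot n=-\sin\ell_{\lambda'}\sin\phi+O(R^{-1}).$$
So the continuous function $b'=z_l\cdot n/w$ takes values of opposite signs and of size $1/\ep$ where $\phi=\pm\alpha$. Choose a compact interval $P'\subset P_1$ with $b'(P')=\mathcal I_l$. On $P'$ we have $\phi=O(R^{-1})$, and hence $n=n_{\lambda'}+O(R^{-1})$ during the whole flight. The energy \eqref{energy} is conserved, so \eqref{width} holds again, and the dipole arrives along $\lambda'$. Moreover,
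$$\Delta t=\frac{\ep D\ell_{\lambda'}}\Gamma+O(\ep/R),\qquad
\Gamma p=\ep\Gamma D\,n_{\lambda'}+O(\ep/R)\quad\text{at the new arrival}.$$
By Step 1, \eqref{flight} and \eqref{int}, every $z_m$ with $m\ne j$ has moved by $U_m\Delta t+O(\ep/R)$. This proves all components of \eqref{incr} except that of $Z_j$. The remaining one follows from $\sum_m\kappa_m\Delta Z_m=0$ and $\sum_m\kappa_m(U+V_{\lambda'})_m=0$.
\end{proof}

\begin{lemma}\label{lem-shadow}
For every chain $\bar z$ there is a sequence of collision-free solutions $(z,y_+,y_-)$ of the point vortex system with $N+2$ vortices such that $z\to\bar z$ and $|y_+-y_-|\to0$, uniformly on $[0,T]$.
\end{lemma}

\begin{proof}
On a piece of the chain with leg $\lambda$, the curve $(\bar z(t),t)$ is a reparametrized integral curve of $F_\lambda$. Sample this integral curve with step $\ep$, and attach to the successive samples the leg $\lambda$ and its reverse in turn. Between two pieces, repeat the junction point at most $N$ times, with free legs that lead from the last vortex visited to the start of the next leg.

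We obtain points $(\bar z^\nu,\bar t^\nu)$ and legs $\lambda_\nu$, for $0\le\nu\le\nu_*=O(1/\ep)$. Each leg starts where the previous one ends, and $(\bar z^\nu,\lambda_\nu)\in\mathcal S$. Moreover,
$$(\bar z^{\nu+1},\bar t^{\nu+1})-(\bar z^\nu,\bar t^\nu)=\ep F_{\lambda_{\nu+1}}(\bar z^\nu)+O(\ep^2),$$
except for a bounded number of steps, where the error is $O(\ep)$.

At $t=0$ take $z=\bar z(0)$, and let a dipole of width $\ep D(z)$ arrive along $\lambda_0$. Use its impact parameter as the index, ranging over the corresponding interval $P_0=\mathcal I_j$. These states satisfy \eqref{energy}. Repeated use of Lemma \ref{lem-step} gives intervals $P_0\supset P_1\supset\cdots$, arrival times $t^\nu$ and vectors $Z^\nu$. As long as the lemma applies, \eqref{incr} and the discrete Gronwall inequality give
$$|Z^\nu-\bar z^\nu|+|t^\nu-\bar t^\nu|\le C(R^{-1}+\ep)\qquad\text{on all of }P_\nu .$$
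For large $R$ this is less than $\rho/2$. So the lemma applies at every step up to $\nu_*$, and $t^{\nu_*}>T$. Any point of $P_{\nu_*}$ gives a solution with $|z-\bar z|\le C/R+O_R(\ep)$ and $w=O_R(\ep)$ on $[0,T]$. It remains to let $\ep\to0$ and then $R\to\infty$.
\end{proof}

\subsection{The smooth solutions}

For $\zeta\in C^\infty(\Sp)$ put $\xi=x\times\nabla\zeta$ and
$$K_\zeta(x,y)=\frac{(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^2}.$$
This kernel is bounded. It vanishes when $x$ and $y$ lie in a cap on which $\zeta$ is affine. Since $(y\times x)\cdot\nabla\zeta(x)=y\cdot\xi(x)$, the symmetrization of \cite{De,Sch} gives
\begin{equation}\label{sym}
\int\omega\,\boldsymbol v\cdot\nabla\zeta\,dx=-\frac12\iint K_\zeta(x,y)\,\omega(x)\omega(y)\,dx\,dy .
\end{equation}
The next lemma is a weak form on the sphere of the theorem in \cite{MP}.

\begin{lemma}\label{lem-smooth}
Let $z:[0,T]\to\mathcal Z$ solve \eqref{pv}. If smooth solutions of \eqref{euler} satisfy $\omega_\ep(0)\rightharpoonup\omega_{z(0)}$ and $\|\omega_\ep\|_{L^1}\to\sum_i|\kappa_i|$, then $\omega_\ep(t)\rightharpoonup\omega_{z(t)}$ in the sense of \eqref{reg}.
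\end{lemma}

\begin{proof}
Choose a small $r_0$ such that the $z_i(t)$ stay at distance greater than $5r_0$ from each other, and let $B_i(t)=\{|x-z_i(t)|<r_0\}$. Let $\chi$ be smooth and nonincreasing, with $\chi(s)=1-s$ for $s\le r_0^2$ and $\chi(s)=0$ for $s\ge4r_0^2$. Put
$$\zeta=\sum_i(\operatorname{sgn}\kappa_i)\,\chi(|x-z_i|^2).$$
Let $\eta_i(t,x)$ be smooth cutoffs, equal to $1$ on $B_i$ and supported where $|x-z_i|\le2r_0$. For $\omega=\omega_\ep$ define
$$I=\int(|\omega|-\zeta\omega)\,dx,\qquad m_i=\int\eta_i\,\omega\,dx,\qquad E=I+\sum_i|m_i-\kappa_i|.$$
Then $E$ is bounded, $E(0)\to0$, and
\begin{equation}\label{coer}
I\ge\sum_i\int_{B_i}|x-z_i|^2|\omega|\,dx+r_0^2\int_{\Sp\setminus\bigcup B_i}|\omega|\,dx .
\end{equation}

We differentiate in time and use \eqref{sym}. By \eqref{coer}, every term that involves the vorticity outside the caps is $O(I)$. The $\eta_i$ are constant on each cap, so $|\dot m_i|\le CI$. On $B_i$ we have $\zeta=\pm(2x\cdot z_i-1)$, so the interaction of a cap with itself does not contribute to $\dot I$. Let $\boldsymbol v_i$ be the velocity induced by the vorticity in the other caps. Since $z_i\cdot\dot z_i=0$ and $x\cdot\boldsymbol v_i(x)=0$, we get
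$$|\dot I|\le2\sum_i\int_{B_i}\big|(x-z_i)\cdot(\dot z_i-\boldsymbol v_i(x))\big|\,|\omega|\,dx+CI .$$
By \eqref{pv} and \eqref{coer}, $|\dot z_i-\boldsymbol v_i(x)|\le C(|x-z_i|+\sqrt E)$ on $B_i$. Hence $\dot E\le CE$, and $E\to0$ uniformly on $[0,T]$. Together with \eqref{coer}, this proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}:} By Lemmas \ref{lem-chain} and \ref{lem-shadow}, there are exact solutions with $N+2$ point vortices whose vorticities converge weakly to $\omega_{z(t)}$, uniformly in $t$. For each of them, replace the initial Dirac masses by small smooth bumps of the same circulations and apply Lemma \ref{lem-smooth}. Weak convergence is metrizable on bounded subsets of $\mathcal M$, so a diagonal sequence satisfies (i) and (ii).

For the last assertion we show that the $X_{ij}$ span $\ker dJ$ whenever the $z_i$ span $\mathbb R^3$. They lie in this kernel, which has dimension $2N-3$. Suppose that a tangent vector $(a_i)$ is orthogonal to all $X_{ij}$, and put $\xi_i=z_i\times a_i/\kappa_i$. Then $z_i\cdot\xi_j+z_j\cdot\xi_i=0$ for all $i,j$.

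If $z_1,z_2,z_3$ is a basis, the linear map $S$ with $Sz_m=\xi_m$ for $m\le3$ is antisymmetric. The relations with $j\le 3$ then give $\xi_i=Sz_i$ for every $i$. So the orthogonal complement of the $X_{ij}$ has dimension at most three, as required. Since $\dot z-U\in\ker dJ$, equation \eqref{ctrl} can be solved for $f$. The solution of least norm is continuous in $t$, because the rank is constant. \qed

\section{Regularization for the case of general vorticity}\label{sec3}

We now let $N\to\infty$, and we must keep the cost bounded. It is subadditive in $f$, and with $r_{ij}=|z_i-z_j|$ it satisfies
\begin{equation}\label{cost2}
\mathcal C(z,f)\le\sum_{i<j}\big(f_{ij}^+r_{ij}^2+2\pi f_{ij}^-r_{ij}\big).
\end{equation}
Negative coefficients are expensive at short range. Incompressibility will allow us to use positive ones almost exclusively.

\subsection{The linear problem}

\begin{lemma}\label{lem-K}
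For every $\zeta\in C^\infty(\Sp)$, one has $\sup K_\zeta=\sup(-K_\zeta)=[\zeta]$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a shortest arc from $y$ to $x$, of length $L$ and unit speed. The number $K_\zeta(x,y)$ is the derivative of $\ln|x-y|=\ln(2\sin\frac L2)$ along $\xi$. By the first variation of length,
$$K_\zeta(x,y)=\frac12\cot\frac L2\int_0^L\nabla_{\gamma'}\xi\cdot\gamma'\,ds=\frac12\cot\frac L2\int_0^L\nabla^2\zeta(\gamma',\gamma'\times\gamma)\,ds .$$
Hence $|K_\zeta|\le[\zeta]$. The integrand changes sign when $\gamma'$ is turned through a right angle. So both $[\zeta]$ and $-[\zeta]$ are approached as $L\to0$.
\end{proof}

Let $\Sigma=\Sp\times\{+,-\}$ consist of two copies of the sphere, one for each sign of the vorticity. In vector formulas a point of $\Sigma$ stands for its position in $\mathbb R^3$. For a smooth symmetric function $g$ on $\Sigma\times\Sigma$ we define the flux
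$$\boldsymbol m_g(x)=\int_\Sigma g(x,y)\,y\times x\,dy .$$

\begin{lemma}\label{lem-dual}
Let $\Phi=(\Phi_+,\Phi_-)\in C^\infty(\Sigma)$ have mean zero on each sheet.
\begin{itemize}
\item[(i)] Suppose that $\Lambda>0$ and $|\langle\Phi_++\Phi_-,\zeta\rangle|\le\Lambda[\zeta]$ for all $\zeta\in C^\infty(\Sp)$. Then $\Phi$ is a uniform limit of functions $-\Div\boldsymbol m_g$ with
\begin{equation}\label{g}
g\ge0,\qquad\frac12\iint_{\Sigma\times\Sigma}g(x,y)\,|x-y|^2\,dx\,dy\le\Lambda .
\end{equation}
\item[(ii)] Suppose that $\int_\Sigma x\,\Phi\,dx=0$. Then $\Phi=-\Div\boldsymbol m_g$ for a kernel $g$ with $\|g\|_\infty\le C\|\Phi\|_\infty$. The map $\Phi\mapsto g$ is linear and continuous in $C^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $\mathcal R$ of these functions is convex and invariant under rotations. If $\Phi$ is not in its uniform closure, the Hahn--Banach theorem gives a measure $\zeta$ on $\Sigma$ with
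$$\sup_{\Psi\in\mathcal R}\langle\Psi,\zeta\rangle<\langle\Phi,\zeta\rangle .$$
Averaging $\zeta$ over small rotations does not increase the left side and changes the right side little. So we may take $\zeta=(\zeta_+,\zeta_-)$ smooth. As in \eqref{sym},
$$\langle-\Div\boldsymbol m_g,\zeta\rangle=-\frac12\iint g\,|x-y|^2K_\zeta\,dx\,dy .$$
The left side of the strict inequality is therefore $\Lambda\sup(-K_\zeta)$, where the supremum includes points $x,y$ on different sheets.

If $\nabla\zeta_+\ne\nabla\zeta_-$ at some point, then two points of different sheets which approach it from a suitable direction make this supremum infinite. Hence $\zeta_+-\zeta_-$ is constant. By Lemma \ref{lem-K} the inequality becomes $\Lambda[\zeta_+]<\langle\Phi_++\Phi_-,\zeta_+\rangle$, which is a contradiction.

(ii) Let $\boldsymbol e=\nabla(-\Delta)^{-1}\Phi$ on each sheet, so that $-\Div\boldsymbol e=\Phi$ and $\int_\Sigma\boldsymbol e\,dx=\int_\Sigma x\,\Phi\,dx=0$. Put $\boldsymbol a=x\times\boldsymbol e$, and define a matrix $S$ by $Sx=\int_\Sigma y\,(\boldsymbol a(y)\cdot x)\,dy$. It is symmetric, because $\int_\Sigma y\times\boldsymbol a\,dy=-\int_\Sigma\boldsymbol e\,dy=0$. With $c=3/(8\pi)$, let
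$$g(x,y)=c\,\big(\boldsymbol a(x)\cdot y+\boldsymbol a(y)\cdot x\big)-c^2\,x\cdot Sy .$$
Since $c\int_\Sigma y\otimes y\,dy$ is the identity, $\int_\Sigma g(x,y)\,y\,dy=\boldsymbol a(x)$. Thus $\boldsymbol m_g=\boldsymbol a\times x=\boldsymbol e$.
\end{proof}

\subsection{The finite-dimensional approximation}

\begin{lemma}\label{lem-part}
Let $\omega\in C^\infty([0,T]\times\Sp)$ have mean zero at each time, and let $\boldsymbol v$ be its Biot--Savart velocity. Suppose that $0<\Lambda<\Gamma^2$ and that, for all $t$ and $\zeta$,
$$\|\omega(t)\|_{L^1}<A,\qquad|\langle\partial_t\omega+\boldsymbol v\cdot\nabla\omega,\zeta\rangle|\le\Lambda[\zeta].$$
Then $\omega(t)$ is a weak limit, uniformly in $t$, of measures $\omega_{z(t)}$, where the paths $z$ satisfy the hypothesis of Theorem \ref{thm1} with this $\Gamma$ and with $\sum_i|\kappa_i|=A$.
\end{lemma}

\begin{proof}
\emph{Step 1: a smooth interaction law.} For a small $\delta>0$ define a signed density on $\Sigma$ by
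$$\varrho_\pm=\tfrac12\Big(\omega\pm\big(\sqrt{\omega^2+\delta^2}+c(t)\big)\Big),$$
where $c(t)>0$ is chosen so that $\int\varrho_\pm\,dx=\pm A/2$. Then $\varrho$ is smooth, it vanishes nowhere, and $\varrho_++\varrho_-=\omega$. The function $\Phi=\partial_t\varrho+\Div(\varrho\boldsymbol v)$ satisfies the hypothesis of Lemma \ref{lem-dual}\,(i) at each time.

Fix $\eta>0$. Using a partition of unity in $t$, we find a smooth kernel $g(t,x,y)$ which satisfies \eqref{g} and $|\Phi+\Div\boldsymbol m_g|<\eta$.

For $\beta>0$, let $\boldsymbol v_\beta$ be defined like $\boldsymbol v$, with $|x-y|^2$ replaced by $|x-y|^2+\beta^2$. These kernels commute with rotations and converge in $L^1$, so $\boldsymbol v_\beta\to\boldsymbol v$ in $C^\infty$ as $\beta\to0$. For small $\beta$ the function
$$\Phi'=\partial_t\varrho+\Div(\varrho\boldsymbol v_\beta+\boldsymbol m_g)$$
thus satisfies $|\Phi'|<2\eta$. The hypothesis with affine $\zeta$ shows that $J(\omega)$ is constant. The integrals of $\varrho\boldsymbol v_\beta$ and $\boldsymbol m_g$ over $\Sigma$ vanish by antisymmetry. Hence $\int_\Sigma x\,\Phi'\,dx=0$, and Lemma \ref{lem-dual}\,(ii) gives $\Phi'=-\Div\boldsymbol m_{g'}$ with $|g'|\le C\eta$.

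It follows that $\varrho$ solves exactly
\begin{equation}\label{mf}
\partial_t\varrho+\Div(\varrho\,\boldsymbol u[\varrho])=0,\qquad
\boldsymbol u[\mu](x)=\int_\Sigma\mathcal H(t,x,y)\,y\times x\,d\mu(y),
\end{equation}
with the smooth symmetric kernel
$$\mathcal H(t,x,y)=\frac1{|x-y|^2+\beta^2}+\frac{(g+g')(t,x,y)}{\varrho(t,x)\varrho(t,y)} .$$
For fixed $\eta$, the field $\boldsymbol u[\varrho]=\boldsymbol v_\beta+\boldsymbol m_{g+g'}/\varrho$ is bounded in $C^1$ uniformly in $\beta$.

\emph{Step 2: the particles.} On each sheet choose a maximal $h$-separated set of points $z_i(0)$, and let $\kappa_i$ be the integral of $\varrho(0)$ over the Voronoi cell of $z_i(0)$. Then
$$0<|\kappa_i|\le Ch^2,\qquad\sum_i\kappa_i=0,\qquad\sum_i|\kappa_i|=A.$$
Let $\mu_h=\sum_i\kappa_i\boldsymbol\delta_{z_i}$, viewed on $\Sigma$, and move the points by $\dot z_i=\boldsymbol u[\mu_h](z_i)$. This is a smooth system on $(\Sp)^N$, and collisions have codimension two. After an arbitrarily small change of the initial points, the positions in $\Sp$ stay distinct on $[0,T]$.

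Both $\mu_h$ and $\varrho$ solve \eqref{mf} with the same kernel $\mathcal H$. Test their difference with functions transported by $\boldsymbol u[\varrho]$, and apply Gronwall's inequality. This gives $\mu_h(t)\to\varrho(t)$ in the dual of $C^1(\Sigma)$ as $h\to0$, uniformly in $t$. Hence $\omega_{z(t)}\rightharpoonup\omega(t)$ uniformly, and $\boldsymbol u[\mu_h]\to\boldsymbol u[\varrho]$ in $C^1$. In particular, for small $h$, points of the same sheet remain $c_\eta h$-separated, where $c_\eta>0$ does not depend on $\beta$.

\emph{Step 3: the cost.} The points solve \eqref{ctrl} with the continuous coefficients
$$f_{ij}=\frac{|\kappa_i\kappa_j|\,(g+g')(z_i,z_j)}{|\varrho(z_i)\varrho(z_j)|}-\kappa_i\kappa_j\frac{\beta^2}{r_{ij}^2(r_{ij}^2+\beta^2)} .$$
We apply \eqref{cost2} to each term and let $h\to0$; all limits are uniform in $t$. By \eqref{g}, the term with $g$ costs at most $\Lambda+o(1)$. The term with $g'$ costs at most $C\eta+o(1)$.

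For points of different sheets the last term is positive. Its cost is at most
$$\iint|\varrho_+(x)\varrho_-(y)|\,\frac{\beta^2}{|x-y|^2+\beta^2}\,dx\,dy+o(1)\le C\beta+o(1).$$
For points of the same sheet it is negative. By the separation and $|\kappa_j|\le Ch^2$, its cost is at most
$$2\pi\sum\frac{|\kappa_i\kappa_j|\,\beta^2}{r_{ij}(r_{ij}^2+\beta^2)}\le C_\eta\int_0^\infty\frac{\beta^2\,dr}{r^2+\beta^2}\le C_\eta\beta .$$
Altogether $\sup_t\mathcal C\le\Lambda+C\eta+C_\eta\beta+o(1)$. This is less than $\Gamma^2$ if we choose $\eta$, $\beta$ and $h$ small, in this order.
\end{proof}

For instance, Lemma \ref{lem-part} and Theorem \ref{thm1} apply to a smooth Navier--Stokes solution, run forward or backward in time. One dipole can thus imitate a viscosity of either sign.

\smallskip

\noindent{\bf Proof of Theorem \ref{thm2}:} By \eqref{sym} and Lemma \ref{lem-K}, a smooth solution with $\|\omega\|_{L^1}\le A$ satisfies (i) and (ii) with $B=A^2/2$. Both conditions pass to the limit \eqref{reg}.

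Conversely, assume (i) and (ii). Then the path is weakly continuous. Extend it by constants outside $[0,T]$, and average it with smooth weights over small time shifts and small rotations. The resulting smooth paths satisfy (i) and (ii) with the same constants, and they converge weakly to $\omega$, uniformly in $t$. By \eqref{sym} and Lemma \ref{lem-K}, each of them satisfies
$$|\langle\partial_t\omega+\boldsymbol v\cdot\nabla\omega,\zeta\rangle|\le(B+A^2/2)[\zeta].$$
Apply Lemma \ref{lem-part}, with $A$ slightly increased and $\Gamma^2$ slightly larger than $B+A^2/2$, and then Theorem \ref{thm1}. A diagonal sequence has the required properties.

Finally, Bochner's formula gives
$$\int\big|\nabla^2\zeta-\tfrac12(\Delta\zeta)\,\mathrm{Id}\big|^2dx=\frac12\int\Delta\zeta\,(\Delta+2)\zeta\,dx .$$
So $[\zeta]$ controls the $L^2$ distance from $\zeta$ to the affine functions. For a smooth path in $\mathcal M$ with constant $J$, the derivative $\partial_t\omega$ is orthogonal to these functions, and (ii) follows. \qed

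\smallskip

\noindent{\bf Proof of Corollary \ref{cor}:} By the same averaging we may assume that $\boldsymbol v$ is smooth. Its vorticity has constant $J$, because $J(\omega)$ is a fixed multiple of $\int x\times\boldsymbol v\,dx$. So Theorem \ref{thm2} applies. The Biot--Savart operator is compact from $\mathcal M$ to $L^p$ for $p<2$, and hence \eqref{reg} implies convergence of the velocities in $C([0,T];L^p)$. \qed

\section{Regularization for the case of a weak dipole}\label{sec4}

When $\Gamma$ is small, the dipole cannot cancel the field $U$. We use instead that $(\Sp)^N$ has finite volume.

\begin{lemma}\label{lem-trans}
Let $N\ge3$ and $\Gamma>0$. Let $O_0,O_1\subset(\Sp)^N$ be open sets such that $J(O_0)\cap J(O_1)$ has an interior point. Then some collision-free solution of \eqref{ctrl}, with piecewise constant $f$ and $\sup_t\mathcal C<\Gamma^2$, leads from $O_0$ to $O_1$.
\end{lemma}

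\begin{proof}
Call $f$ small if $\sum_{i<j}|f_{ij}|\le\Gamma^2/(4\pi)$. Then $\mathcal C\le\Gamma^2/2$ at every configuration. Let $O\subset\mathcal Z$ be the open set of points that can be reached from $O_0\cap\mathcal Z$ with small piecewise constant $f$.

For constant $f$, the field $W_f=U+\sum f_{ij}X_{ij}$ is Hamiltonian for the sum of the area forms weighted by $\kappa_i$. So it preserves volume. Its flow exists for all time almost everywhere, by the argument of \cite{DP}, which we recall. The interaction of two vortices does not change their distance. Hence $Q=\sum_{i<j}\ln(2/r_{ij})$ satisfies
$$|W_fQ|\le C\sum_{i,j,l\ \mathrm{distinct}}\frac1{r_{ij}\,r_{il}}\in L^1\big((\Sp)^N\big).$$
By volume preservation and Fubini's theorem, $Q$ stays bounded in finite time along almost every orbit.

For small $f$, the forward flow of $W_f$ maps $O$ into itself. Since the volume is finite, $O$ is invariant up to a null set, and $W_f\boldsymbol1_O=0$ in the sense of distributions on $\mathcal Z$. Subtracting the equation for $f=0$, we get $X_{ij}\boldsymbol1_O=0$ on $\mathcal Z$. This holds on all of $(\Sp)^N$, because $\boldsymbol1_O$ is bounded and the collision set has codimension two. Consequently the brackets of the $X_{ij}$ also annihilate $\boldsymbol1_O$.

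Up to nonzero constant factors, $X_{ij}$ and $[X_{ij},X_{jl}]$ are the Hamiltonian fields of $z_i\cdot z_j$ and $\det(z_i,z_j,z_l)$. At a regular point of $J$ two of the vectors, say $z_1$ and $z_2$, are linearly independent. The functions
$$z_1\cdot z_2,\qquad z_1\cdot z_l,\qquad z_2\cdot z_l,\qquad\det(z_1,z_2,z_l)$$
then determine the configuration smoothly up to a rotation. So their differentials have rank $2N-3$, and their Hamiltonian fields span $\ker dJ$.

Now $J$ is a moment map for the action of $SO(3)$. We use the theorem that the moment map of a compact connected group acting on a compact connected symplectic manifold has connected fibers; see \cite{LMTW}. Over its regular values, $J$ is thus a fiber bundle with connected fibers. Therefore $\boldsymbol1_O$ agrees there almost everywhere with a function of $J$.

The critical values of $J$ lie on finitely many spheres. So $J(O_0)\cap J(O_1)$ contains a nonempty open set $\Omega$ of regular values. Since $O\supset O_0\cap\mathcal Z$, the above function equals $1$ almost everywhere on $\Omega$. Hence almost every point of the nonempty open set $O_1\cap J^{-1}(\Omega)$ belongs to $O$.
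\end{proof}

\noindent{\bf Proof of Theorem \ref{thm3}:} (i) Three distinct points of $\Sp$ are not all parallel, so $J$ is a submersion at $z^0$ and $z^1$. Apply Lemma \ref{lem-trans} to shrinking neighborhoods of these points, and then Theorem \ref{thm1}.

(ii) Let $A=\max\{\|\mu_0\|_{\mathcal M},\|\mu_1\|_{\mathcal M}\}$, which we may assume to be positive. Write each of $\mu_0,\mu_1$ as a difference of two positive measures of mass $A/2$. Approximate each of these four measures by $M$ atoms of mass $A/(2M)$. We get two configurations with the same circulations, whose angular momenta differ by $o(1)$ as $M\to\infty$.

Fix $\eta>0$. To both configurations add a pair of vortices with circulations $\pm\eta$ at each of the three coordinate vectors of $\mathbb R^3$. Let $O_0,O_1$ be the sets obtained by moving every point by less than $\eta$. Moving only the added vortices already changes $J$ over a ball whose radius does not depend on $M$. So for large $M$ the set $J(O_0)\cap J(O_1)$ has an interior point.

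Lemma \ref{lem-trans} and Theorem \ref{thm1}, with $\Gamma=\eta$, now give a smooth solution with $\|\omega\|_{L^1}=A+8\eta$. Its initial and final states lie within $C\eta$ of $\mu_0$ and $\mu_1$ in the dual of $C^1(\Sp)$. Letting $\eta\to0$ completes the proof. \qed

\end{document}
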